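\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\chr}{\mathrm{Char}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Am}{\mathcal A}

\begin{document}
\title{Newton polygons and character varieties of knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
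The $A$-polynomial describes the image of the $\SL_2$ character variety of a knot complement in the character variety of the boundary torus. We prove that only finitely many $A$-polynomials have a given Newton polygon, and we extend this to links and to $\GL_n$. The proof rests on an upper bound for the Mahler measure in terms of the polygon. For every polygon, this bound is attained by a factor of the $A$-polynomial of a hyperbolic knot. When the canonical component is real, the bound shows that the area of the polygon controls the hyperbolic volume. We also prove finiteness for exact curves of any genus with given boundary coefficients, and we disprove a conjecture of Brumfiel and Hilden on the kernel of the peripheral map, along with its weak form stated by Berest and Samuelson.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and motivation}

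Let $M$ be a compact oriented 3-manifold whose boundary is a torus, such as the exterior of a knot $K\subset S^3$. Most topological applications of the $\SL_2(\C)$ character variety of $M$ go through the restriction map
\[
\alpha:\chr(M)\to\chr(T^2).
\]
Fix a basis $\mu,\lambda$ of $\pi_1(T^2)$; for a knot, take the meridian and longitude. The target of $\alpha$ is a quotient of $(\C^*)^2$, whose coordinates $x,y$ are the eigenvalues of $\mu,\lambda$ on a common eigenvector. Lift the image of $\alpha$ to $(\C^*)^2$ and keep the one-dimensional components of its closure. The squarefree equation of this curve, with coprime integer coefficients, is the \emph{$A$-polynomial} $A_M(x,y)$ of \cite{CCG94}. For a knot we write $A_K$.

The Newton polygon of $A_M$ is topological in nature, since the slopes of its sides are boundary slopes of incompressible surfaces. The coefficients on its boundary are also understood: the edge polynomials are products of cyclotomic polynomials \cite{CCG94}, and the vertex coefficients are $\pm1$ \cite{CL97}. We know of no comparable bound on the interior coefficients.

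In \cite{BS18}, Berest and Samuelson looked for properties of $\alpha$ that hold for every knot. They studied deformations of $\alpha$ in which the target moves in a family of cubic surfaces, and they ended by asking about higher rank and about the relation of the peripheral map to $A_K$. In this paper we keep the target fixed and ask how much freedom the image of $\alpha$ has. The answer is that the Newton polygon leaves only finitely many choices.

\begin{theorem}\label{thm_finite}
For each lattice polygon $\Delta$, only finitely many polynomials with Newton polygon $\Delta$ occur as $A_M$, as $M$ ranges over all compact oriented 3-manifolds with torus boundary. Explicitly, if $\Delta$ has width $d_x$ and height $d_y$, then the absolute values of the coefficients of $A_M$ add up to at most
\[
2^{\,d_x+d_y+\Area(\Delta)}.
\]
\end{theorem}

Finiteness persists for links and in higher rank. If $\partial M$ consists of $b$ tori, the joint peripheral eigenvalues of representations into $\GL_n(\C)$ sweep out a set of dimension at most $nb$ in $(\C^*)^{2nb}$. Let $A_n(M)$ be the union of the $nb$-dimensional components of its closure.

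\begin{theorem}\label{thm_rank}
For given $n$, $b$ and $d$, only finitely many varieties of degree at most $d$ occur as $A_n(M)$.
\end{theorem}

Both theorems come from a sharp inequality. Following \cite{BRV03,GM21}, call a Laurent polynomial $P(x,y)$ \emph{exact} if the form
\[
\eta=\eta(x,y)=\log|y|\,d\arg x-\log|x|\,d\arg y
\]
is exact on the smooth locus of each component of $\{P=0\}$. Every $A$-polynomial is exact. Call $P$ \emph{normalized} if the coefficient at some vertex of its Newton polygon has absolute value $1$. The \emph{Mahler measure} $m(P)$ is the mean of $\log|P|$ over $|x|=|y|=1$. The \emph{amoeba} $\Am_P\subset\R^2$ is the image of $\{P=0\}$ under $(\log|x|,\log|y|)$.

Let $\Lambda(\theta)=-\int_0^\theta\log|2\sin s|\,ds$ be the Lobachevsky function, and let $v_3=3\Lambda(\pi/3)=1.0149\ldots$ be the volume of the regular ideal tetrahedron. If $e_1,\dots,e_n$ are the sides of $\Delta$, viewed as vectors in counterclockwise order, put
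\begin{equation}\label{eq_Phi}
\Phi(\Delta)=\max_{\theta_1\le\dots\le\theta_n\le\theta_1+\pi}\ \sum_{j<k}\det(e_j,e_k)\,\Lambda(\theta_k-\theta_j).
\end{equation}

\begin{theorem}\label{thm_sharp}
Let $\Delta$ be a lattice polygon with nonempty interior. There is an irreducible normalized exact polynomial $P_\Delta$ with Newton polygon $\Delta$ that has the following property. For every normalized exact $P$ with Newton polygon $\Delta$, we have $\Am_P\subset\Am_{P_\Delta}$ and
\[
\pi\,m(P)\ \le\ \pi\,m(P_\Delta)\ =\ \Phi(\Delta)\ \le\ 2v_3\,\Area(\Delta).
\]
The last inequality is an equality when $\Delta$ is a triangle.
\end{theorem}

Guilloux and March\'e \cite{GM21} bounded the Mahler measure of an exact polynomial from below. Combining the two bounds, we obtain a relation between the geometry of a knot and its Newton polygon.

\begin{corollary}\label{cor_vol}
Let $K\subset S^3$ be a hyperbolic knot, and suppose that a component of $\chr(S^3\setminus K)$ containing a discrete faithful character is invariant under complex conjugation. If $\Delta$ is the Newton polygon of $A_K$, then
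\[
\Vol(S^3\setminus K)\le v_3\,\Area(\Delta).
\]
\end{corollary}

Boyd and Rodriguez-Villegas \cite[Sec.~8]{BRV03} raised the question of whether exact polynomials can move in continuous families. Guilloux and March\'e obtained a finiteness result in genus at most one and expected the restriction on the genus to be unnecessary. The boundary coefficients have to be controlled, since $y-(x-1)(x-\zeta)$ is exact whenever $|\zeta|=1$. We show that nothing else is needed.

\begin{theorem}\label{thm_rigid}
Only finitely many exact polynomials in $\C[x^{\pm1},y^{\pm1}]$ have a given Newton polygon and given coefficients on its boundary.
\end{theorem}

Theorem \ref{thm_sharp} cannot be improved by restricting it to factors of $A$-polynomials of knots.

\begin{theorem}\label{thm_real}
An irreducible curve $C\subset(\C^*)^2$ is a component of $\{A_K=0\}$ for some knot $K\subset S^3$ if and only if $C$ is defined over $\Qb$, the symbol $\{x,y\}$ is torsion in $K_2(\Qb(C))$, and $C$ is not one of the lines $x=\pm1$. The knot can be chosen hyperbolic. Every $P_\Delta$ divides the $A$-polynomial of a hyperbolic knot.
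\end{theorem}

The construction behind this theorem also disproves the two conjectures on the kernel of the peripheral map stated in \cite[Sec.~8.2]{BS18} (see Theorem \ref{thm_bh}).

The closest earlier work is \cite{GM21}, which studies exact curves through their amoebas. Using an argument of Ghys, it also proves the analogue of the first sentence of Theorem \ref{thm_real} for arbitrary 3-manifolds. We pass to knots in $S^3$ by a theorem of Johnson and Livingston \cite{JL89}. Our main analytic tool is the Monge-Amp\`ere inequality of Passare and Rullg{\aa}rd \cite{PR04}. The curves $P_\Delta=0$ are rational Harnack curves. Such curves, their Monge-Amp\`ere equation and their relation to hyperbolic volume are known from real algebraic geometry and dimer models \cite{MR01,Ken02,KO06}. The new point is that exactness forbids holes in the amoeba, and this allows every exact curve to be compared with a Harnack curve.

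We proceed in the following order. Section \ref{sec_back} collects background on symbols and amoebas. In Section \ref{sec_ext} we construct $P_\Delta$, and in Section \ref{sec_amoeba} we prove Theorems \ref{thm_sharp} and \ref{thm_finite} and Corollary \ref{cor_vol}. Theorem \ref{thm_rigid} is proved in Section \ref{sec_rigid} and Theorem \ref{thm_real} in Section \ref{sec_real}. Section \ref{sec_further} treats higher rank and the Brumfiel-Hilden kernel.

\section{Character varieties, symbols and amoebas}\label{sec_back}

In this section we recall why $A$-polynomials are exact, and we state the facts about convex functions that we will use.

A monomial substitution given by a matrix in $\SL_2(\Z)$ preserves $\eta$, Mahler measures and areas. Suppose $P$ is not a monomial and has coefficient $1$ at some vertex. After such a substitution and multiplication by a monomial, we may assume that this vertex is the unique highest one and that
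\begin{equation}\label{eq_monic}
P=y^d+f_1(x)y^{d-1}+\dots+f_d(x),\qquad f_d\ne0,
\end{equation}
where the $f_i$ are Laurent polynomials.

\subsection{Symbols}
For a field $F$, the group $K_2(F)_\Q$ is the quotient of $\bigwedge^2(F^*\otimes\Q)$ by the span of the elements $z\wedge(1-z)$. The class of $f\wedge g$ is written $\{f,g\}$. Any field extension induces an injection on $K_2(\cdot)_\Q$, by transfer and specialization.

\begin{definition}
Let $k$ be an algebraic extension of $\Q$. A nonzero $P\in k[x^{\pm1},y^{\pm1}]$ is a \emph{$K_2$-polynomial} if $\{x,y\}=0$ in $K_2(k(C))_\Q$ for each component $C$ of $\{P=0\}\subset\Gm^2$.
\end{definition}

The next lemma is standard; for $\SL_2$ it is due to \cite{CCG94}.

\begin{lemma}\label{lem_symbol}
Let $M$ be a compact oriented 3-manifold whose boundary consists of tori with positively oriented bases $\mu_j,\lambda_j$. Let $\rho:\pi_1(M)\to\GL_n(F)$, with $F$ algebraically closed. If $(x_i,y_i)$ are the joint eigenvalues of all the pairs $\rho(\mu_j),\rho(\lambda_j)$, listed with multiplicity, then $\sum_i\{x_i,y_i\}=0$ in $K_2(F)_\Q$. In particular, every $A$-polynomial is a $K_2$-polynomial.
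\end{lemma}

\begin{proof}
Commuting matrices $g,h\in\SL(F)$ define a map from a torus to $B\SL(F)$, and hence a class $g\star h\in H_2(\SL(F))=K_2(F)$. For diagonal matrices $g\star h=\sum\{g_{ii},h_{ii}\}$ by \cite[\S8]{Mil71}. The same formula holds for upper triangular matrices: conjugation by a one-parameter subgroup joins the pair to its diagonal part over $F[s]$, and $K_2(F[s])=K_2(F)$. Apply this to $\rho\oplus\rho^*$. Since $\partial M$ bounds, we get $2\sum\{x_i,y_i\}=0$.

For the last statement, the set of eigenvalue pairs is constructible and defined over $\Q$. So the generic point of a component $C$ of $\{A_M=0\}$ comes from a representation over the algebraic closure of $\Q(C)$. Its joint eigenvalues are $(x,y)$ and $(x^{-1},y^{-1})$.
\end{proof}

The following is a form of the theorem of Cooper and Long \cite{CL97}. We need it over number fields, so we include a proof.

\begin{lemma}\label{lem_integral}
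Let $P$ be a $K_2$-polynomial over a number field $k$, with coefficient $1$ at some vertex. Then all coefficients of $P$ are algebraic integers.
\end{lemma}

\begin{proof}
We may assume \eqref{eq_monic}. Let $w$ be a discrete valuation of $k$. For $r\in\R$, extend it to $k(x)$ by $w_r(\sum c_ix^i)=\min_i(w(c_i)+ir)$, and then to an algebraic closure of $k(x)$. The least valuation of a root $y$ of $P$ is
\[
\phi(r)=\min_i\, w_r(f_i)/i .
\]
This is a continuous function with finitely many linear pieces, each of the form $br+c$ with $b,c\in\Q$.

The map $f\wedge g\mapsto w_r(f)\wedge w_r(g)\in\bigwedge_\Q^2\R$ kills $z\wedge(1-z)$, because the valuations of $z$ and $1-z$ are equal unless one of them is zero. Hence $r\wedge\phi(r)=0$. Taking $r$ irrational shows that $c=0$ on every piece. Thus $\phi(0)=0$, and all coefficients are $w$-integral.
\end{proof}

\subsection{The dilogarithm}
The Bloch-Wigner function $D$ is continuous on $\mathbb P^1(\C)$, vanishes at $0,1,\infty$, and has maximum $v_3$. It satisfies (see \cite{Zag07})
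\begin{equation}\label{eq_D1}
dD(z)=-\eta(z,1-z),\qquad D\Big(\frac1{1-z}\Big)=D(z),\qquad D(e^{2i\theta})=2\Lambda(\theta).
\end{equation}
Moreover, if $a=e^{2i\theta}$, $a'=e^{2i\theta'}$, $a''=e^{2i\theta''}$ and $a\neq a'$, then
\begin{equation}\label{eq_D2}
D\Big(\frac{a''-a}{a'-a}\Big)=\Lambda(\theta'-\theta)+\Lambda(\theta''-\theta')+\Lambda(\theta-\theta'').
\end{equation}
The form $\eta(f,g)$ is alternating and bimultiplicative in $f,g$. So the first identity in \eqref{eq_D1} shows that \emph{a $K_2$-polynomial over $k$ is exact under every embedding $k\to\C$}.

We will also use the usual description of the punctures of a curve $\{P=0\}$. Suppose $x,y$ have orders $(a,b)\ne(0,0)$ at a point of its smooth projective model. Then $(a,b)$ is an inward normal to a side of the Newton polygon, and the value of $y^ax^{-b}$ at this point is a power of a root of the edge polynomial of that side. The period of $\eta$ around the point is $2\pi\log|y^ax^{-b}|$. For squarefree $P$, the vectors $(a,b)$ belonging to a side add up to that side rotated by $\pi/2$.

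\subsection{Amoebas and the Monge-Amp\`ere operator}
We write $|E|$ for the Lebesgue measure of $E\subset\R^2$. A convex function $f$ with subdifferential $\partial f$ has Monge-Amp\`ere measure $\MA(f)(E)=|\partial f(E)|$. For smooth $f$ this measure has density $\det D^2f$. The \emph{comparison principle} \cite[Thm.~1.4.6]{Gut01} says the following. If $f,g$ are continuous convex functions on $\Delta$ that agree on $\partial\Delta$, and $\MA(f)\le\MA(g)$ in the interior $\Delta^\circ$, then $f\ge g$.

Let $P=\sum c_{p}\,x^{p_1}y^{p_2}$ have Newton polygon $\Delta$, and put $h_\Delta(w)=\max_{p\in\Delta}\langle p,w\rangle$. The \emph{Ronkin function} $N_P(u,v)$ is the mean of $\log|P|$ over $|x|=e^u$, $|y|=e^v$. Thus $m(P)=N_P(0)$.

\begin{theorem}[\cite{PR04}]\label{thm_PR}
The function $N_P$ is convex, and $N_P-h_\Delta$ is bounded. Moreover:
\begin{enumerate}
\item $N_P$ is affine on a connected open set if and only if that set is disjoint from $\Am_P$. In that case its gradient lies in $\Delta$.
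\item For each vertex $p$ of $\Delta$, there is a component of $\R^2\setminus\Am_P$ on which $N_P(w)=\langle p,w\rangle+\log|c_p|$.
\item $\MA(N_P)$ has total mass $\Area(\Delta)$, and $\MA(N_P)(E)\ge\pi^{-2}|E\cap\Am_P|$ for all Borel sets $E$. In particular, $\Am_P$ has finite area.
\end{enumerate}
\end{theorem}

\section{The extremal curve of a polygon}\label{sec_ext}

In this section we construct $P_\Delta$, together with an explicit solution of a Monge-Amp\`ere equation on $\Delta$. We assume that $\Delta^\circ$ is nonempty. We write $e_j=(b_j,c_j)$ and
\[
d_{jk}=\det(e_j,e_k),\qquad W(\theta)=\sum_{j<k}d_{jk}\,\Lambda(\theta_k-\theta_j),\qquad a_j=e^{2i\theta_j}.
\]
Note that $\sum_kd_{jk}=0$, because $\sum e_k=0$. Since $\Lambda$ is odd and $\pi$-periodic, each term of $W$ is symmetric in $j,k$. So $W$ depends only on the points $a_j$, and we may relabel the sides cyclically.

\subsection{The variational problem}

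\begin{proposition}\label{prop_area}
We have $\Phi(\Delta)\le2v_3\Area(\Delta)$, with equality for triangles.
\end{proposition}

\begin{proof}
Fix $\theta$. Both $W(\theta)$ and the signed area $\frac12\sum_{j<k}d_{jk}$ make sense for any closed polygonal path $e_1,\dots,e_n$ in $\R^2$. Both are invariant under $\SL_2(\R)$. Both are linear in the ordinates of the vertices when the abscissae are fixed.

Using $\SL_2(\R)$ and a translation, arrange that no side of $\Delta$ is vertical and that the leftmost and rightmost vertices lie on the horizontal axis. The upper boundary is then the graph of a concave piecewise linear function that vanishes at its endpoints. Such a function is a sum of tent functions, one for each break point. The same applies, with the opposite sign, to the lower boundary. By linearity, it suffices to prove $W(\theta)\le 2v_3\Area$ for a path that runs counterclockwise around a triangle with subdivided sides.

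Let $E_1,E_2,E_3$ be the sides of this triangle. The indices split into three sets $I_1,I_2,I_3$ such that $e_j=w_jE_i$ for $j\in I_i$, where $w_j>0$ and $\sum_{j\in I_i}w_j=1$. Then
\[
W(\theta)=2\Area\!\!\sum_{j\in I_1,\,k\in I_2,\,l\in I_3}\!\! w_jw_kw_l\big(\Lambda(\theta_k-\theta_j)+\Lambda(\theta_l-\theta_k)+\Lambda(\theta_j-\theta_l)\big).
\]
By \eqref{eq_D2}, each bracket is at most $v_3$. If $\Delta$ is a triangle, equality holds for $\theta_j=j\pi/3$.
\end{proof}

\begin{lemma}\label{lem_crit}
We have $\Phi(\Delta)>0$. At a point where the maximum \eqref{eq_Phi} is attained, the $a_j$ are distinct, and
\begin{equation}\label{eq_crit}
\sum_{k\ne j}d_{jk}\log|a_j-a_k|=0\qquad\text{for all }j.
\end{equation}
\end{lemma}

\begin{proof}
Taking $\theta_1=0$, $\theta_2=\pi/3$ and $\theta_3=\dots=\theta_n=2\pi/3$ gives $W=d_{12}v_3>0$. So at a maximum the $a_j$ are not all equal. If some of them coincide, then after a cyclic relabelling
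\[
\theta_1=\dots=\theta_s<\theta_{s+1}\le\dots\le\theta_n<\theta_1+\pi,\qquad 2\le s<n.
\]
Increasing $\theta_s$ by a small $\epsilon>0$ changes $W$ by
\[
\det(e_1+\dots+e_{s-1},\,e_s)\,\epsilon\log(1/\epsilon)+O(\epsilon).
\]
The determinant is twice the area spanned by three distinct vertices of $\Delta$ in counterclockwise order, so it is positive. This contradicts maximality. Hence the $a_j$ are distinct and $\partial W/\partial\theta_j=0$, which is \eqref{eq_crit}.
\end{proof}

\subsection{The curve}
Fix a maximizing $\theta$. On the open unit disk $\mathbb D$, let $\varphi_j(t)=\arg(1-t/a_j)\in(-\pi/2,\pi/2)$. As $t$ moves counterclockwise along the unit circle, all the $\varphi_j$ increase at the same rate, except that $\varphi_j$ drops by $\pi$ at $a_j$. So for a suitable $q\in\R^2$, the bounded harmonic map
\[
\psi=(\psi_1,\psi_2)=q-\frac1\pi\sum_j\varphi_j\,e_j
\]
is equal, on the arc from $a_j$ to $a_{j+1}$, to the vertex of $\Delta$ between $e_j$ and $e_{j+1}$. The next lemma is a version of the Rad\'o-Kneser-Choquet theorem.

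\begin{lemma}\label{lem_diffeo}
The map $\psi$ is a diffeomorphism $\mathbb D\to\Delta^\circ$.
\end{lemma}

\begin{proof}
The point $\psi(t)$ is the average of the vertices, weighted by the harmonic measures of the arcs. So it lies in $\Delta^\circ$. As $t$ approaches a point of the circle, all weights except two adjacent ones tend to zero. Hence $\psi:\mathbb D\to\Delta^\circ$ is proper, and it suffices to show that $d\psi$ is invertible everywhere.

Suppose $d(\ell\circ\psi)$ vanishes at $t_0\in\mathbb D$, for a nonzero linear functional $\ell$. Then the form
\[
\beta=\sum_j\ell(e_j)\frac{dt}{t-a_j}
\]
vanishes at $t_0$. Let $r$ be the number of nonzero residues $\ell(e_j)$. The residues sum to zero, so $\beta$ has exactly $r-2$ zeros on $\mathbb P^1$.

The $r$ poles cut the circle into $r$ arcs. By convexity of $\Delta$, the residues change sign exactly twice around the circle, so $r-2$ of these arcs have residues of the same sign at both ends. On such an arc, the function $\sum\ell(e_j)\log|t-a_j|$ has a critical point, while its harmonic conjugate $\sum\ell(e_j)\varphi_j$ is constant. So $\beta$ vanishes somewhere on the arc. This accounts for all zeros of $\beta$, a contradiction.
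\end{proof}

Define rational functions of $t$ by
\begin{equation}\label{eq_param}
x=e^{i\pi q_2}\prod_j(1-t/a_j)^{-c_j},\qquad y=e^{-i\pi q_1}\prod_j(1-t/a_j)^{b_j}.
\end{equation}
They are finite and nonzero away from the $a_j$, including at $t=\infty$. On $\mathbb D$ we have
\begin{equation}\label{eq_arg}
\arg x=\pi\psi_2,\qquad\arg y=-\pi\psi_1 .
\end{equation}
The vertices of $\Delta$ are lattice points, so $x$ and $y$ are real on the unit circle. The closure of the image of \eqref{eq_param} is therefore an irreducible curve defined over $\R$. Let $P_\Delta$ be a normalized real equation for it.

The order vectors $(-c_j,b_j)$ have distinct directions. So the map from $\mathbb P^1$ to the smooth model of the curve is totally ramified at each of the $n\ge3$ points $a_j$, and by the Riemann-Hurwitz formula it has degree one. It follows that $P_\Delta$, multiplied by a suitable monomial, has Newton polygon $\Delta$.

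\begin{proposition}\label{prop_tau}
The polynomial $P_\Delta$ is exact. There is a continuous convex function $\tau$ on $\Delta$, smooth on $\Delta^\circ$, such that
\[
\det D^2\tau=\pi^2,\qquad\tau|_{\partial\Delta}=0,\qquad\min\tau=-\Phi(\Delta)/\pi,\qquad\nabla\tau(\Delta^\circ)\subset\Am_{P_\Delta}.
\]
\end{proposition}

\begin{proof}
Put $z_{jk}=(t-a_j)/(a_k-a_j)$. By \eqref{eq_D1},
\[
\eta(1-t/a_j,\,1-t/a_k)=-dD(z_{jk})+\log|a_j-a_k|\,(d\varphi_j-d\varphi_k).
\]
Multiply by $d_{jk}$ and sum over $j<k$. The left side becomes $\eta(x,y)$, and the logarithmic terms cancel by \eqref{eq_crit}. Thus $\eta=dV$, where
\[
V(t)=\Phi(\Delta)-\sum_{j<k}d_{jk}\,D(z_{jk})
\]
is continuous on $\mathbb P^1$. This proves exactness.

For $t=e^{2i\vartheta}$, formula \eqref{eq_D2} gives
\[
D(z_{jk})=\Lambda(\theta_k-\theta_j)+\Lambda(\vartheta-\theta_k)-\Lambda(\vartheta-\theta_j).
\]
The terms containing $\vartheta$ cancel in the sum, because $\sum_kd_{jk}=0$. So $V=0$ on the unit circle. At $t=0$ we have $z_{jk}=1/(1-a_k/a_j)$, so $D(z_{jk})=2\Lambda(\theta_k-\theta_j)$ and $V(0)=-\Phi(\Delta)$.

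Set $\tau=\pi^{-1}V\circ\psi^{-1}$ on $\Delta^\circ$. It extends continuously by zero to $\partial\Delta$. Write $u=\log|x|$ and $v=\log|y|$. By \eqref{eq_arg}, $\eta=\pi(u\,d\psi_1+v\,d\psi_2)$, so $\nabla\tau=(u,v)$ lies in the amoeba. On a curve we have $d\log x\wedge d\log y=0$, and the real part of this identity reads
\[
du\wedge dv=d\arg x\wedge d\arg y=\pi^2\,d\psi_1\wedge d\psi_2.
\]
Hence $\det D^2\tau=\pi^2$, and $\tau$ is strictly convex or strictly concave. It vanishes on the boundary and is negative at $\psi(0)$, so it is convex. Finally $u=v=0$ at $t=0$, so $\psi(0)$ is its minimum point.
\end{proof}

\subsection{Example: the triangle and the square}
For the unit triangle, $P_\Delta$ is $1+x+y$ up to signs, and $\Phi=v_3$. Theorem \ref{thm_sharp} then recovers Smyth's value $m(1+x+y)=v_3/\pi$. For the unit square, \eqref{eq_crit} forces the $a_j$ to be equally spaced. So $\Phi=4\Lambda(\pi/4)=1.83\ldots$, which is half the volume of the regular ideal octahedron.

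\section{Amoebas of exact curves}\label{sec_amoeba}

In this section we compare an arbitrary exact curve with the extremal one, and we draw the consequences for $A$-polynomials.

\subsection{The comparison}
Exactness enters only through the following lemma.

\begin{lemma}\label{lem_solid}
Let $P$ be normalized and exact, with Newton polygon $\Delta$. Then all vertex coefficients have absolute value $1$, and $N_P\ge h_\Delta$. On each component of $\R^2\setminus\Am_P$ we have $N_P=h_\Delta=\langle p,\cdot\,\rangle$ for some vertex $p$.
\end{lemma}

\begin{proof}
We may assume \eqref{eq_monic}. Let $y_1(x),\dots,y_d(x)$ be the roots of $P$. By Jensen's formula,
\[
N_P(u,v)=\frac1{2\pi}\int_{|x|=e^u}\sum_k\max\big(v,\log|y_k(x)|\big)\,d\arg x .
\]
Let $U$ be a component of $\R^2\setminus\Am_P$. Choose $(u,v)\in U$ so that the reduced curve is smooth and unramified over the circle $|x|=e^u$. Over this circle no root has absolute value $e^v$. So the number $s$ of roots with $|y_k|<e^v$ is constant, and the other roots trace out a 1-cycle $\gamma$ on the curve. On $\gamma$ we have $\log|y|\,d\arg x=\eta+u\,d\arg y$. Since $\int_\gamma\eta=0$, we get
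\[
N_P(u,v)=sv+s'u,\qquad s'=\frac1{2\pi}\int_\gamma d\arg y .
\]
The integers $s,s'$ do not change when $(u,v)$ moves slightly. Thus the affine function $N_P|_U$ has zero constant term.

By Theorem \ref{thm_PR}(2), it follows that $|c_p|=1$ at every vertex $p$. Convexity then gives $N_P\ge\langle p,\cdot\,\rangle$ everywhere, so $N_P\ge h_\Delta$. On any component $U$ we have $N_P=\langle p,\cdot\,\rangle\le h_\Delta$ for some $p\in\Delta$. So equality holds on the open set $U$, and this forces $p$ to be a vertex.
\end{proof}

Assume now that $\Delta^\circ$ is nonempty, and consider the Legendre transform
\[
\sigma_P(p)=\sup_{w\in\R^2}\big(\langle p,w\rangle-N_P(w)\big).
\]
It is convex and lower semicontinuous. It is finite exactly on $\Delta$, because $N_P-h_\Delta$ is bounded. Recall that $w\in\partial\sigma_P(p)$ if and only if $p\in\partial N_P(w)$, and that $N_P$ is the Legendre transform of $\sigma_P$. In particular $m(P)=-\min\sigma_P$.

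\begin{proposition}\label{prop_sigma}
If $P$ is normalized and exact, then $\sigma_P$ is continuous on $\Delta$ and vanishes on $\partial\Delta$. Moreover, $\MA(\sigma_P)(E)\le\pi^2|E|$ for all Borel sets $E\subset\Delta^\circ$.
\end{proposition}

\begin{proof}
Since $N_P\ge h_\Delta$, we have $\sigma_P\le0$ on $\Delta$. Suppose $\sigma_P(p)=-\epsilon<0$ for some $p\in\partial\Delta$. Then $N_P\ge\langle p,\cdot\,\rangle+\epsilon$. The Lipschitz function $h_\Delta-\langle p,\cdot\,\rangle$ vanishes on the ray spanned by an outward normal at $p$. So $N_P>h_\Delta$ on a half-strip around this ray. By Lemma \ref{lem_solid} the half-strip lies in $\Am_P$, which is impossible because $\Am_P$ has finite area. Hence $\sigma_P=0$ on $\partial\Delta$. Continuity at the boundary follows from lower semicontinuity and $\sigma_P\le0$.

For the last claim we may take $E$ compact. Let $F$ be the set of points of $\partial\sigma_P(E)$ at which $N_P$ is differentiable. Convex functions are differentiable almost everywhere, so $|F|=\MA(\sigma_P)(E)$. We have $\partial N_P(F)\subset E$. Off the amoeba the gradient of $N_P$ is a vertex, so $F\subset\Am_P$. Theorem \ref{thm_PR}(3) now gives
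\[
|E|\ge\MA(N_P)(F)\ge\pi^{-2}|F|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sharp}]
By Propositions \ref{prop_tau} and \ref{prop_sigma} and the comparison principle, $\sigma_P\ge\tau$ for every normalized exact $P$ with Newton polygon $\Delta$.

We claim that equality holds for $P=P_\Delta$. The amoeba of $P_\Delta$ contains $\nabla\tau(\Delta^\circ)$, which has area $\pi^2\Area(\Delta)$. Comparing total masses, we see that the inequality in Theorem \ref{thm_PR}(3) is an equality for $P_\Delta$. Let $E\subset\Delta^\circ$ be compact and put $F=\partial\sigma_{P_\Delta}(E)$. Then $E\subset\partial N_{P_\Delta}(F)$, so $|E|\le\pi^{-2}|F|$. Thus $\MA(\sigma_{P_\Delta})\ge\MA(\tau)$, and the comparison principle gives $\sigma_{P_\Delta}\le\tau$. This proves the claim.

It follows that $\pi\,m(P_\Delta)=-\pi\min\tau=\Phi(\Delta)$. Taking Legendre transforms, we also get
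\[
h_\Delta\le N_P\le N_{P_\Delta}.
\]
At the origin this gives $m(P)\le m(P_\Delta)$. Off $\Am_{P_\Delta}$, the two outer functions agree and are locally affine. So $N_P$ is locally affine there, and $\Am_P\subset\Am_{P_\Delta}$ by Theorem \ref{thm_PR}(1). The remaining statements are Proposition \ref{prop_area}.
\end{proof}

If $\Delta$ has empty interior, we may assume that $P$ depends only on $y$. On a component $y=c$ we have $\eta=\log|c|\,d\arg x$, so exactness means that all roots have absolute value $1$. Therefore
\begin{equation}\label{eq_main}
m(P)\le\frac{2v_3}{\pi}\,\Area(\Delta)
\end{equation}
holds for all normalized exact polynomials.

\subsection{Finiteness of $A$-polynomials}
By Mahler's inequality \cite{Mah62}, $\sum|c_p|\le2^{d_x+d_y}e^{m(P)}$. Since $2v_3/\pi=0.646\ldots<\log2$, we deduce from \eqref{eq_main} that
\begin{equation}\label{eq_length}
\sum_p|c_p|\le2^{\,d_x+d_y+\Area(\Delta)}
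\end{equation}
for every normalized exact polynomial.

\begin{proof}[Proof of Theorem \ref{thm_finite}]
By Lemmas \ref{lem_symbol} and \ref{lem_integral}, each vertex coefficient of $A_M$ divides all the other coefficients. It is therefore $\pm1$. So $A_M$ is normalized and exact, and \eqref{eq_length} applies.
\end{proof}

\begin{corollary}\label{cor_numberfield}
Over a fixed number field $k$ there are, up to scalars, only finitely many $K_2$-polynomials with a given Newton polygon.
\end{corollary}

\begin{proof}
Scale a vertex coefficient to $1$. The coefficients are then integers of $k$ by Lemma \ref{lem_integral}. They are bounded in every complex embedding by \eqref{eq_length}.
\end{proof}

\subsection{Hyperbolic volume}
We use two known results. The first is the lower bound of \cite{GM21}: if $P$ is irreducible, normalized and exact, with $\eta=dV$, then $V$ extends continuously to the smooth projective model of the curve, and
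\begin{equation}\label{eq_GM}
\max V-\min V\le2\pi\,m(P).
\end{equation}
The second is Hodgson's formula (see \cite[Sec.~4]{CCG94} and \cite[Sec.~2]{Dun99}). The volume of a representation is continuous along a curve of characters, and its differential is $\pm\frac12\eta(x^2,y^2)=\pm\eta(x^2,y)$. Here $x^2,y^2$ are the holonomies of $\mu,\lambda$.

\begin{proof}[Proof of Corollary \ref{cor_vol}]
We can write $A_K(x,y)=B(x^2,y)$ by \cite[Thm.~3.5]{CL98}. Then $B$ is a normalized $K_2$-polynomial, and its Newton polygon has area $\frac12\Area(\Delta)$.

The given component $X_0$ is a curve on which the trace of $\mu$ is not constant. Let $Y\to X_0$ be a finite surjection from a smooth irreducible curve on which the eigenvalues $x,y$ are defined. Then $(x^2,y)$ maps $Y$ to the zero set of an irreducible factor $P$ of $B$, which we normalize. By Hodgson's formula, the volume on $Y$ is the pullback of $\pm V$ plus a constant.

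By assumption, $X_0$ contains a discrete faithful character and its complex conjugate. These have volumes $\pm\Vol(S^3\setminus K)$. The Newton polygon of $P$ is a Minkowski summand of that of $B$, so \eqref{eq_GM} and \eqref{eq_main} give
\[
2\,\Vol(S^3\setminus K)\le2\pi\,m(P)\le2v_3\,\Area(\Delta).\qedhere
\]
\end{proof}

\begin{remark}
We do not know whether the hypothesis on complex conjugation can be dropped. We also stress that Theorem \ref{thm_finite} counts polynomials. It does not assert that only finitely many knots share an $A$-polynomial.
\end{remark}

\section{Rigidity of exact curves}\label{sec_rigid}

This section contains the proof of Theorem \ref{thm_rigid}. The coefficients are now arbitrary complex numbers, so a bound on their size is not enough. We first exclude families, by the usual computation of the derivative of a period. We then pass to finiteness by o-minimality, a device familiar from Hodge theory.

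It suffices to treat irreducible polynomials. Indeed, the Newton polygon of a factor of $P$ is a Minkowski summand of that of $P$, and its edge polynomials divide those of $P$. Up to multiplication by scalars and monomials, this leaves finitely many possibilities for the polygon and the boundary coefficients of the factor. We may also assume that $\Delta^\circ$ is nonempty.

Let $B$ be the constructible set of irreducible polynomials with Newton polygon $\Delta$ and the given boundary coefficients. Let $E\subset B$ be the subset of exact ones.

\begin{lemma}\label{lem_noarc}
The set $E$ contains no nonconstant real analytic arc.
\end{lemma}

\begin{proof}
Let $s\mapsto P_s$ be such an arc, and let $Z$ be its complex Zariski closure, which is irreducible. Spread out the smooth model of the generic curve over $Z$. This gives a smooth variety $Z'$, \'etale onto a dense open subset of $Z$, and a smooth projective family $\mathcal Y\to Z'$ whose fibers are the smooth models of the curves $\{P=0\}$. We may assume that the divisors of $x$ and $y$ are supported on disjoint sections. After shortening the arc, we may lift it to $Z'$ and assume that $\dot P=dP_s/ds$ is nonzero.

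We claim that $\Omega=d\log x\wedge d\log y$ is holomorphic on $\mathcal Y$. Near a section $t=0$, write $x=t^af$ and $y=t^bg$ with $f,g$ invertible. Then
\[
\Omega=\frac{dt}t\wedge d\log(y^ax^{-b})+d\log f\wedge d\log g .
\]
On the section, $y^ax^{-b}$ is a power of a root of a fixed edge polynomial. So it is locally constant there, and the first term has no pole.

Fix a value of $s$ and let $Y$ be the fiber over it. Contracting $\Omega$ with local lifts of the velocity of the arc gives a holomorphic 1-form $\omega$ on $Y$. It does not depend on the lifts, since $\Omega$ restricts to zero on $Y$. On $(\C^*)^2$ we have $d\eta=-\operatorname{Im}\Omega$. So for any smooth family of loops $\gamma_s$ in the fibers, avoiding the sections,
\[
0=\frac d{ds}\int_{\gamma_s}\eta=-\operatorname{Im}\int_{\gamma_s}\omega .
\]
A holomorphic form with real periods on a compact Riemann surface is zero. Hence $\omega=0$, which means that the velocity $(\dot x,\dot y)$ is tangent to the curve $\{P_s=0\}$. Differentiating $P_s(x,y)=0$ shows that $\dot P$ vanishes on this curve, so $P_s$ divides $\dot P$. This is impossible, because $\dot P$ is nonzero and is supported in $\Delta^\circ$.
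\end{proof}

We use the theorem of Cluckers and Miller \cite{CM11}: the class of finite sums of products of globally subanalytic functions and logarithms of positive such functions is closed under integration with parameters. Functions in this class are definable in the structure $\R_{\mathrm{an},\exp}$. This structure is o-minimal and has analytic cell decomposition \cite{DM94}.

\begin{proof}[Proof of Theorem \ref{thm_rigid}]
The smooth loci of the curves $\{P=0\}$, for $P\in B$, form a semialgebraic family. By Hardt's theorem \cite{Har80}, there is a finite semialgebraic partition of $B$ such that this family is semialgebraically trivial over each part.

Over each part, choose finitely many semialgebraic loops that generate the first homology of one fiber, and transport them to the other fibers. We obtain loops $r\mapsto(x(P,r),y(P,r))$, $0\le r\le1$, which are semialgebraic in $(P,r)$. The period of $\eta$ along such a loop is the absolutely convergent integral
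\[
\int_0^1\Big(\log|y|\,\operatorname{Im}\frac{\partial_rx}x-\log|x|\,\operatorname{Im}\frac{\partial_ry}y\Big)\,dr .
\]
By \cite{CM11}, this is a definable function of $P$. The set $E$ is given by the vanishing of these periods, so it is definable. Hence $E$ is a finite union of analytic cells. By Lemma \ref{lem_noarc}, every cell is a point.
\end{proof}

\section{Curves that come from knots}\label{sec_real}

In this section we prove Theorem \ref{thm_real}. We work over local rings, because Section \ref{sec_bh} needs nilpotents. We rely on three known results.

\begin{enumerate}
\item[(a)] Let $G$ be a finitely generated perfect group, normally generated by $g$. Let $h\in G$ commute with $g$, and suppose that the torus class $g\star h\in H_2(G)$ vanishes. Then some knot group maps onto $G$ with $\mu\mapsto g$ and $\lambda\mapsto h$. This is the perfect case of the theorem of \cite{JL89}.
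\item[(b)] Every knot group is the image of the group of a hyperbolic knot under a homomorphism preserving the meridian and longitude. Such a homomorphism is induced by the imitation maps of \cite{Kaw89}.
\item[(c)] For a local ring $R$ with infinite residue field, the map $H_2(\GL_2(R))\to H_2(\GL(R))$ is an isomorphism \cite{NS89}.
\end{enumerate}

Write $d(u)=\mathrm{diag}(u,u^{-1})$, and let $e_{12}(a)$, $e_{21}(a)$ be the elementary matrices.

\begin{proposition}\label{prop_real}
Let $R$ be a local $\Q$-algebra in which every unit is a square. Let $x,y\in R^*$ satisfy $x^2-1\in R^*$ and $\{x,y\}=0$ in $K_2(R)$. Then there are a hyperbolic knot $K$ and a representation $\rho:\pi_1(S^3\setminus K)\to\SL_2(R)$ with $\rho(\mu)=d(x)$ and $\rho(\lambda)=d(y)$.
\end{proposition}

\begin{proof}
We have $\GL_n(R)=\SL_n(R)\rtimes R^*$, and $\SL_n(R)$ is perfect. So
\[
H_2(\GL_n(R))=H_2(\SL_n(R))_{R^*}\oplus H_2(R^*).
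\]
Squares in $R^*$ act on $\SL_2(R)$ by inner automorphisms, so (c) gives $H_2(\SL_2(R))\cong K_2(R)$. The class $d(x)\star d(y)$ corresponds to $2\{x,y\}$, and therefore it vanishes.

Given finitely many $a_i\in R$, choose a positive integer $c$ such that all $a_i\pm c$ are units. Let $U$ consist of these units and $2c$, and let $S$ be the subring generated by the elements $u^{\pm2}$, $u\in U$. It contains $1/(4c)$, and hence it contains
\[
a_i=\big((a_i+c)^2-(a_i-c)^2\big)/(4c).
\]
So $S$ also contains $u^{\pm1}$ for all $u\in U$.

Let $G_S$ be the group generated by the elementary matrices over $S$. It contains $d(u)$ for every unit $u$ of $S$. Since $d(u)e_{12}(a)d(u)^{-1}=e_{12}(u^2a)$, it is generated by $e_{12}(1)$, $e_{21}(1)$ and the $d(u)$ with $u\in U$. The finitely generated groups $G_S$ form a directed family with union $\SL_2(R)$.

Homology commutes with directed unions. So we can choose $S$ containing $x^{\pm1}$, $y^{\pm1}$ and $(x^2-1)^{-1}$ such that $d(x)\star d(y)=0$ in $H_2(G_S)$. The identity
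\[
[d(x),e_{12}(a)]=e_{12}\big((x^2-1)a\big)
\]
and its analogue for $e_{21}$ show that $G_S$ is perfect and normally generated by $d(x)$. Now apply (a) and (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_real}]
The first two conditions are necessary by Lemma \ref{lem_symbol}. For the third, suppose a representation of a knot group has $x=\pm1$ and $y\ne\pm1$. Then $\rho(\mu)$ commutes with a matrix with distinct eigenvalues, so $\rho(\mu)=\pm1$. Since $\mu$ normally generates the group, $\rho$ is central. This contradicts $y\ne\pm1$.

Conversely, let $C$ satisfy the three conditions, and let $F$ be an algebraic closure of $\Qb(C)$. The group $K_2(F)$ is torsion free \cite{BT73}, so Proposition \ref{prop_real} applies with $R=F$. The resulting representation is defined over the coordinate ring of an affine curve dominating $C$. Its specializations realize all but finitely many points of $C$. So $C\subset\{A_K=0\}$.

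It remains to check the conditions for $P_\Delta$. This polynomial is real, and its vertex coefficients are $\pm1$ by Lemma \ref{lem_solid}. The curve has one puncture for each side, so each edge polynomial has only one distinct root. This root must be $\pm1$. In particular, the boundary coefficients are integers.

Any conjugate of $P_\Delta$ under $\mathrm{Aut}(\C)$ therefore defines a rational curve with the same boundary coefficients. On this curve $\eta$ has zero periods around the punctures, so it is exact. By Theorem \ref{thm_rigid} there are finitely many conjugates, and so $P_\Delta$ has algebraic coefficients.

The function field of the curve over $\Qb$ is rational, and $K_2(\Qb)=0$. So its $K_2$ is detected by tame symbols \cite{BT73}. The tame symbols of $\{x,y\}$ are the values of $\pm(y^ax^{-b})^{\pm1}$ at the punctures, and these are $\pm1$. Hence $2\{x,y\}=0$.
\end{proof}

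\section{Further remarks}\label{sec_further}

In this section we return to the two topics with which \cite{BS18} closes: higher rank, and the relation between the $A$-polynomial and the Brumfiel-Hilden algebra.

\subsection{Links and higher rank}
Following the terminology of \cite{DGG16}, call a $\Q$-irreducible subvariety $Z\subset\Gm^{2r}$ a \emph{$K_2$-Lagrangian} if $\dim Z=r$ and
\[
\sum_{i=1}^r\{x_i,y_i\}=0\quad\text{in }K_2(\Q(Z))_\Q .
\]
This relation implies that $\sum d\log x_i\wedge d\log y_i$ vanishes on $Z$, so it cannot hold in dimension greater than $r$. Degrees are measured in $\mathbb P^{2r}$.

The variety $A_n(M)$ is defined over $\Q$, and its components over $\Q$ are $K_2$-Lagrangians by Lemma \ref{lem_symbol}. So Theorem \ref{thm_rank} is a consequence of the following statement.

\begin{theorem}
There are only finitely many $K_2$-Lagrangians of degree at most $d$ in $\Gm^{2r}$.
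\end{theorem}

\begin{proof}
A Lagrangian subspace projects isomorphically onto one of the $2^r$ coordinate Lagrangian subspaces. So after replacing some pairs $(x_i,y_i)$ by $(y_i,x_i^{-1})$, we may assume that $x_1,\dots,x_r$ are algebraically independent on $Z$.

Let $P_j(x_1,\dots,x_r,y_j)$ be the irreducible polynomial over $\Q$ that vanishes on $Z$. Its degree is at most some $d'$ depending only on $d$ and $r$. The generic point of $Z$ is one of the finitely many solutions of $P_1=\dots=P_r=0$ over $\Q(x_1,\dots,x_r)$. So it suffices to show that there are finitely many possibilities for each $P_j$ up to scalars. We treat $P=P_1$.

Fix $N>2d'$, and let $k$ be the $N$-th cyclotomic field. For a tuple $\zeta=(\zeta_2,\dots,\zeta_r)$ of $N$-th roots of unity, put $P_\zeta=P(x_1,\zeta,y_1)$. We claim that $P_\zeta$ is either zero or a $K_2$-polynomial.

Suppose $P_\zeta\ne0$. Let $C$ be a component of $\{P_\zeta=0\}\subset\Gm^2$, and let $F$ be an algebraic closure of $k(C)$. There is a homomorphism to $F$ from the subring of $\Q(Z)$ generated by $x_1^{\pm1},\dots,x_r^{\pm1},y_1^{\pm1}$. It sends $x_i$ to $\zeta_i$ for $i\ge2$, and it sends $x_1,y_1$ to the coordinates on $C$. By Chevalley's extension theorem, it extends to a place of $\Q(Z)$ with values in $F$. Restrict this place to the units of its valuation ring, and extend it arbitrarily to a linear map
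\[
s:\Q(Z)^*\otimes\Q\to F^*\otimes\Q .
\]

The map $\bigwedge^2s$ respects the relations $z\wedge(1-z)$. This is clear if $z$ and $1-z$ are both units. If one of them has positive valuation, then the other reduces to $1$. If $z$ has negative valuation, then $(1-z)/z$ reduces to $-1$, so $s(1-z)=s(z)$. Thus we get a map $K_2(\Q(Z))_\Q\to K_2(F)_\Q$. It kills $\{x_i,y_i\}$ for $i\ge2$, because $\zeta_i$ is torsion. So $\{x_1,y_1\}=0$ in $K_2(F)_\Q$, and the claim follows.

By Corollary \ref{cor_numberfield}, there are finitely many possibilities for the collection of all the $P_\zeta$, each taken up to a nonzero scalar. Suppose $P$ and $P'$ give the same collection. View them as vectors of coefficients of monomials in $x_1,y_1$, with entries in $\Q[x_2,\dots,x_r]$. The $2\times2$ minors of this pair of vectors have degree less than $N$ and vanish at every $\zeta$. So they vanish identically, and $P'/P\in\Q(x_2,\dots,x_r)$. Both polynomials are irreducible and involve $y_1$, so $P'/P$ is a constant.
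\end{proof}

\subsection{The kernel of the peripheral map}\label{sec_bh}
Let $\Gamma$ be the group of a knot $K$. Its Brumfiel-Hilden algebra $H[\Gamma]$ is the quotient of $\C[\Gamma]$ in which all elements $g+g^{-1}$ are made central \cite{BH95}. Let $J$ be the kernel of the map
\[
\C[x^{\pm1},y^{\pm1}]\to H[\Gamma],\qquad x\mapsto\mu,\quad y\mapsto\lambda .
\]
Every representation into $\SL_2$ of a commutative algebra factors through $H[\Gamma]$, so $J\subset\langle A_K\rangle$. Section 8.2 of \cite{BS18} records the conjecture of Brumfiel and Hilden that $J=\langle A_K\rangle$. It also proposes the weaker equality
\begin{equation}\label{eq_weak}
\langle J,\,x-x^{-1}\rangle=\langle A_K,\,x-x^{-1}\rangle .
\end{equation}

\begin{theorem}\label{thm_bh}
For every $N\ge1$ there is a hyperbolic knot with $J\subset\langle(y-1)^NA_K\rangle$. For such a knot $J\ne\langle A_K\rangle$, and \eqref{eq_weak} fails.
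\end{theorem}

\begin{proof}
Let $F$ be an algebraic closure of $\Q(x)$, and put
\[
f=\sum_{i=1}^N\big(s_i^4+t_i^4+x\,s_i^2t_i^2\big),\qquad R=F[s_1,t_1,\dots,s_N,t_N]\big/\langle\partial_{s_i}f,\,\partial_{t_i}f\rangle .
\]
For $N=1$, the relations in degree four are $s^3t=st^3=0$ and $s^4=t^4=-\frac x2s^2t^2$. So $s^2t^2\ne0$, and all monomials of degree five vanish. In general $R$ is a tensor product of $N$ such algebras. Hence $R=F\oplus\mathfrak n$ with $\mathfrak n$ nilpotent, and all units of $R$ are squares. The element $v=\sum s_i^2t_i^2$ satisfies $v^N\ne0$ and $v^{N+1}=0$. In $\Omega^1_{R/\Q}$ we have $df=v\,dx$.

Put $y=\exp(xv)$. By Bloch's theorem \cite{Blo75}, the kernel of $K_2(R)\to K_2(F)$ is isomorphic to
\[
\ker\big(\Omega^1_{R/\Q}\to\Omega^1_{F/\Q}\big)\big/d\mathfrak n,
\]
and $\{\exp a,b\}$ corresponds to $a\,db/b$ up to sign. So $\{y,x\}$ corresponds to $\pm v\,dx=\pm df$, and it is zero. Let $K$ be the knot given by Proposition \ref{prop_real}.

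The algebra $H[\Gamma]$ is defined over $\Q$, so $J$ is generated by rational polynomials. Any such polynomial $Q\in J$ satisfies $Q(x,\exp(xv))=0$ in $R$. The minimal polynomial of $\exp(xv)$ over $F$ is $(T-1)^{N+1}$. Hence $J\subset\langle(y-1)^{N+1}\rangle$. Since $J\subset\langle A_K\rangle$ and $A_K$ is squarefree, we get $J\subset\langle(y-1)^NA_K\rangle$.

If \eqref{eq_weak} held, setting $x=1$ would show that $(y-1)^NA_K(1,y)$ divides $A_K(1,y)$. This forces $A_K(1,y)=0$, which contradicts Theorem \ref{thm_real}.
\end{proof}

\end{document}
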